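\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\calo{\mathcal O}
\def\cala{\mathcal A}
\def\call{\mathcal L}
\def\calf{\mathcal F}
\def\calg{\mathcal G}
\def\caln{\mathcal N}
\def\calk{\mathcal K}
\def\cale{\mathcal E}
\def\rr{\mathbb R}
\def\G{\Gamma}
\def\na{\nabla}
\def\pp{\partial}
\def\vf{\varphi}
\def\vp{\varepsilon}
\def\ii{\mathrm i}
\def\Res{\mathrm{Re}\,}
\def\Ims{\mathrm{Im}\,}
\def\<{\langle}
\def\>{\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Stabilization of Navier--Stokes equations\\ by normal boundary feedback controllers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth equilibrium of the Navier--Stokes equations in a smooth bounded domain of $\rr^d$, $d=2,3$, is locally stabilizable by a boundary velocity which is exactly normal to the wall and is supported in an arbitrarily small part of it. No spectral or geometric hypothesis is needed. An explicit finite-dimensional sampled feedback gives any prescribed exponential rate. A second feedback reaches the equilibrium in any prescribed time. The linearized system need not have these properties: the missing tangential action is produced by the Reynolds stress of an oscillating boundary layer. The exponential estimate contains the square root of the initial perturbation, and this power is optimal.
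\end{abstract}

\section{Introduction}

Let $\calo\subset\rr^d$, $d=2,3$, be a bounded connected open set with $C^\infty$ boundary $\G$ and outward normal $n$. Let $y_e\in (C^\infty(\overline\calo))^d$ be a stationary solution of
\begin{equation}\label{NS}
y_t-\nu\Delta y+(y\cdot\na)y+\na p=f_e,\qquad \na\cdot y=0\quad\mbox{in }(0,\infty)\times\calo,
\end{equation}
where $\nu>0$. We control the flow through the condition $y=y_e+u$ on $\G$. The perturbation $Y=y-y_e$ then solves
\begin{equation}\label{P}
\begin{array}{ll}
Y_t+\call Y+(Y\cdot\na)Y+\na p=0,\quad \na\cdot Y=0&\mbox{in }(0,\infty)\times\calo,\\[1mm]
Y=u\ \mbox{ on }(0,\infty)\times\G,\qquad Y(0)=Y_0,
\end{array}
\end{equation}
where
$$\call Y=-\nu\Delta Y+(Y\cdot\na)a+(b\cdot\na)Y$$
and $a=b=y_e$. We also allow arbitrary solenoidal $a,b\in(C^\infty(\overline\calo))^d$. The linear part of \eqref{P} is the Stokes--Oseen system
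\begin{equation}\label{O}
w_t+\call w+\na p=0,\quad\na\cdot w=0\ \mbox{ in }(0,\infty)\times\calo,\qquad w=u\ \mbox{ on }(0,\infty)\times\G.
\end{equation}

Barbu \cite{B} stabilized \eqref{O}, and locally \eqref{P} for $d=2$, by an explicit oblique feedback. He assumed that the unstable eigenvalues are semisimple and that the normal derivatives of the corresponding adjoint eigenfunctions are linearly independent. His actuators can be tilted as close to $n$ as desired, but the limit case
\begin{equation}\label{normal}
u=g\,n,\qquad \int_\G g(t,x)\,dx=0,
\end{equation}
of pure blowing and suction is excluded.

Here we settle the limit case for the nonlinear system and remove both assumptions. The scalar $g$ is supported in an arbitrary nonempty open set $\G_0\subset\G$. For each $\gamma>0$, Theorem \ref{t1} gives an explicit feedback of the form \eqref{normal}, with finitely many sensors and actuators, such that
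\begin{equation}\label{intro}
\|Y(t)\|_{L^2}\le Ce^{-\gamma t}\|Y_0\|_{L^2}^{1/2}
\end{equation}
for all data small in $L^2$, in dimension two or three. Theorem \ref{t2} gives a normal feedback for which $y=y_e$ after any prescribed time. In particular, \eqref{NS} is small-time locally exactly controllable to its equilibria by the normal velocity alone. Unlike the feedback of \cite{B}, ours are nonlinear and read the state at discrete times. A departure from the linear theory is unavoidable: by Theorem \ref{t3}, system \eqref{O} may admit no stabilizing normal control at all, and the power $1/2$ in \eqref{intro} cannot be increased in general.

When all components of $u$ are available, stabilization without spectral assumptions is well understood; see \cite{F,R,BT1,BT2}. Explicit proportional laws are developed further in \cite{Mu}. Localized tangential controllers, assisted by an interior force, are treated in \cite{LPT}. For interior controls in dimension two, finite-time and quantitative rapid stabilization are proved in \cite{X,XXZ}. The earlier results on normal controllers that we know either concern channels, where Fourier series are available \cite{B0,VK,Mu}, or require a unique continuation property of Fattorini type \cite{BT2}, which can fail. The closest work is that of Chowdhury and Ervedoza \cite{CE}. For the fluid at rest in a periodic two-dimensional channel, controlled on the upper wall, they used the nonlinearity to obtain any exponential rate with open-loop normal controls. We pass from that setting to arbitrary domains, equilibria and control regions, to dimension three, to feedback laws, and to finite time.

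Several ideas below come from elsewhere. Recovering uncontrollable directions by a power series expansion goes back, for partial differential equations, to Coron and Cr\'epeau \cite{CC} and is the method of \cite{CE}. Coron and Lissy \cite{CL} used the nonlinearity in another way to replace missing components of an interior force. Time-periodic feedbacks with a square root scaling were built for the Korteweg--de Vries equation in \cite{CRX}. It is known in fluid mechanics that a travelling wave of blowing and suction pumps fluid along a wall \cite{MKSK,HF}. We also use penalized Gramians \cite{GL} and an iteration on shrinking time intervals, of the kind surveyed in \cite{Ma}. The new step is contained in Lemmas \ref{l1} and \ref{l2}. They show that explicitly modulated normal waves on a curved wall reproduce the effect of an arbitrary tangential control, with errors small enough to be iterated.

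Section 2 describes the controllers and states the results, and Section 3 contains the proofs. Section 4 examines flows in a ball and shows that the results are sharp.

\section{The main result}

\subsection{Notation}

We write $\<\cdot,\cdot\>$ and $|\cdot|$ for the scalar product and norm of $L^2(\calo)$, also for vector fields. Let
$$H=\{y\in (L^2(\calo))^d;\ \na\cdot y=0,\ y\cdot n|_\G=0\},\qquad V=H\cap (H^1_0(\calo))^d,$$
let $\Pi$ be the Leray projector, and put $B(f,g,h)=\<(f\cdot\na)g,h\>$. The operator $\cala=\Pi\call$ has domain $(H^2(\calo))^d\cap V$ and compact resolvent, and $-\cala$ generates an analytic semigroup on $H$. Its adjoint is $\cala^*=\Pi\call^*$, with the same domain, where
$$\call^*\vf=-\nu\Delta\vf-(b\cdot\na)\vf+\textstyle\sum_i\vf^i\,\na a^i .$$

Fix a nonempty open set $\G_1\subset\G_0$ whose closure lies in a chart of $\G$ with coordinates $\theta_1,\dots,\theta_{d-1}$. Let $\xi_\iota=\na_\G\theta_\iota$, and let $e_\iota$ be the dual basis of tangent vectors. The tangential part of a vector $v$ is then
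$$v_\tau=\textstyle\sum_\iota(v\cdot e_\iota)\,\xi_\iota.$$
Fix nonnegative functions $\rho\in C_0^\infty(\G_1)$ and $\eta\in C_0^\infty(0,\frac12)$ with $\int_\G\rho=1$ and $\eta=1$ on $[\frac18,\frac38]$. For $0<T\le1$ and a scalar function $g$ on $\G$, set
$$\chi(t,x)=\eta(t/T)\rho(x),\qquad [g]=\Big(g-\rho\int_\G g\Big)n.$$
Thus $[g]$ is a normal field with zero flux.

For $\vf\in D(\cala)$, define the pressure $\pi(\vf)\in H^1(\calo)$ and the boundary stress $S\vf$ by
\begin{equation}\label{S}
\cala^*\vf=\call^*\vf+\na\pi(\vf),\quad \int_\G\rho\,\pi(\vf)=0,\quad S\vf=\pi(\vf)n-\nu\pp_n\vf .
\end{equation}
Since $\vf$ is solenoidal and vanishes on $\G$, the vector $\pp_n\vf$ is tangential. Hence
\begin{equation}\label{flux}
\int_\G[g]\cdot S\vf=\int_\G gn\cdot S\vf=\int_\G g\,\pi(\vf).
\end{equation}

Solutions are understood in the Leray--Hopf sense. Let $u$ be smooth on $[t_0,t_1]\times\G$, have zero flux, and vanish near $t_0$ and $t_1$. A \emph{solution} of \eqref{P} on $[t_0,t_1]$ is a solenoidal field $Y\in C_w([t_0,t_1];L^2)\cap L^2(t_0,t_1;H^1)$ with trace $u$ which satisfies the equation tested against $V$, together with the energy inequality
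\begin{multline}\label{E}
\frac12|z(t)|^2+\int_s^t\big(\nu|\na z|^2+B(z,a,z)\big)\\
\le\frac12|z(s)|^2+\int_s^t\big(B(Y,z,w)-\<w_t+\call w,z\>\big)
\end{multline}
for $s=t_0$ and almost every $s>t_0$, and all $t\in[s,t_1]$. Here $z=Y-w$, and $w$ is a smooth solenoidal field on $[s,t]\times\overline\calo$ with trace $u$. The choice of $w$ is immaterial, as one sees by testing the equation with the difference of two choices. The Galerkin method gives a solution for each $Y(t_0)\in H$, and it is unique if $d=2$ (see \cite{T}). Note that $Y(t_1)\in H$.

A sampled feedback determines $u$ on $[t_\ell,t_{\ell+1}]$ from $Y(t_\ell)$. Closed-loop solutions are obtained by solving on these intervals in succession, so they always exist. For $d=3$, our statements hold for all of them.

\subsection{The main stabilization result}

Both controllers use the following wave. For $k\ge1$ and a smooth vector field $v$ on $[0,T/2]\times\G$, put
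\begin{equation}\label{G}
G_k(v)=\sqrt k\,\chi\sum_{\iota=1}^{d-1}\Big(\cos(k\theta_\iota)\cos(\nu k^2t)+c_\iota\,(v\cdot e_\iota)\sin(k\theta_\iota)\sin(\nu k^2t)\Big).
\end{equation}
Here $\kappa_\iota(x)$ denotes the length of $\xi_\iota(x)$, and
\begin{equation}\label{c}
\omega_\iota=\Res\sqrt{\kappa_\iota^2-\ii}>0,\qquad
c_\iota=-\frac{16\nu\kappa_\iota\omega_\iota^3(\omega_\iota+\kappa_\iota)}{2\omega_\iota+\kappa_\iota}.
\end{equation}

Fix a rate $\gamma>0$ and a sampling period $T\in(0,1]$. Let $X\subset H$ be the space of real elements in the sum of the generalized eigenspaces of $\cala^*$ with $\Res\lambda\le\gamma$. It has finite dimension $N$ and consists of smooth fields. On $X$, the operator $e^{t\cala^*}$ is defined for all real $t$. The modes which a normal control cannot influence in the linear system form the $\cala^*$-invariant space
$$E=\{\psi\in X;\ \rho\,\pi(e^{t\cala^*}\psi)=0\mbox{ on $\G$ for all }t\in\rr\}.$$
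Let $P_E$ be the orthogonal projector on $E$. Choose an orthonormal basis $\psi_1,\dots,\psi_N$ of $X$ whose first $N_0$ elements span $E$. Set $\vf_j(t)=e^{t\cala^*}\psi_j$, $\pi_j=\pi(\vf_j)$, and
$$\calf^0=\Big(\int_0^T\!\!\int_\G\nu^2\chi^2\,\pp_n\vf_i\cdot\pp_n\vf_j\Big)_{i,j\le N_0},\qquad
\calf^1=\Big(\int_0^T\!\!\int_\G\chi^2\pi_i\pi_j\Big)_{i,j>N_0}.$$
We shall prove that these matrices are always invertible. For $y\in H$, put $y_j=\<y,\psi_j\>$ and
\begin{equation}\label{hv}
\begin{gathered}
\vp=|P_Ey|=\Big(\sum_{j\le N_0}y_j^2\Big)^{1/2},\qquad
h=-\chi^2\sum_{i,j>N_0}(\calf^1)^{-1}_{ij}\,y_j\,\pi_i,\\
v=\frac\nu\vp\sum_{i,j\le N_0}(\calf^0)^{-1}_{ij}\,y_j\,\pp_n\vf_i,
\end{gathered}
\end{equation}
with $v=0$ if $\vp=0$. Let $U(y)=[h+\sqrt\vp\,G_k(v)]$. The feedback is
\begin{equation}\label{fb}
u(\ell T+t)=U(Y(\ell T))(t),\qquad 0\le t\le T,\quad \ell=0,1,\dots
\end{equation}
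It has the form \eqref{normal}, is supported in $\G_0$, and depends continuously on the $N$ measurements $y_j$. Its values lie in a fixed space of dimension at most $(d-1)N+d$.

\begin{theorem}\label{t1}
Let $d=2,3$, and let $a,b$, $\G_0$, $\gamma$ and $T$ be as above. For every sufficiently large $k$ there is $r_0>0$ such that, if $Y_0\in H$ and $|Y_0|\le r_0$, every solution of the closed-loop system \eqref{P}, \eqref{fb} satisfies
\begin{equation}\label{decay}
|Y(t)|+\|u(t)\|_{C^m(\G)}\le C_me^{-\gamma t}\big(|Y_0|+|P_EY_0|^{1/2}\big),\qquad t\ge0,
\end{equation}
for all $m\ge0$, with $C_m$ independent of $Y_0$ and of the solution.
\end{theorem}

\begin{remark}\label{r1}
If $E=\{0\}$, the feedback and the estimate are linear. In general, replacing $U(y)$ by $[h]+\vp\chi^2v$ gives a linear oblique sampled feedback which stabilizes \eqref{O} at rate $\gamma$ without the two hypotheses of \cite{B}; see the end of Section 3.4. Stabilizability of \eqref{O} by oblique controls is already known in this generality \cite{BT2}. The content of Theorem \ref{t1} is that the tangential term $\vp\chi^2v$ can be dispensed with in the nonlinear system.
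\end{remark}

\subsection{Stabilization of system \eqref{NS} in finite time}

For $0<T\le1$, define a bounded nonnegative self-adjoint operator $\calg_T$ on $H$ by
$$\<\calg_T\psi,\psi'\>=\int_0^T\!\!\int_\G\chi^2\,Se^{-(T-t)\cala^*}\psi\cdot Se^{-(T-t)\cala^*}\psi' .$$
Let $\sigma>0$. For $y\in H$ with $0<\vp:=|y|\le1$, put
\begin{equation}\label{U2}
\begin{gathered}
\psi=-\vp^{-1}(\calg_T+\vp^{2\sigma}I)^{-1}e^{-T\cala}y,\qquad v(t)=Se^{-(T-t)\cala^*}\psi,\\
k=\vp^{-8\sigma},\qquad \widetilde U_T(y)=\big[\vp\chi^2v\cdot n+\sqrt\vp\,G_k(v)\big].
\end{gathered}
\end{equation}
For all other $y$, put $\widetilde U_T(y)=0$. Given $T_*\in(0,1]$, let
$$t_\ell=T_*\big(1-(1+\sigma/2)^{-\ell/4}\big),\qquad T_\ell=t_{\ell+1}-t_\ell,$$
and consider the normal feedback, supported in $\G_0$,
\begin{equation}\label{fb2}
u(t_\ell+t)=\widetilde U_{T_\ell}(Y(t_\ell))(t)\ \mbox{ for }0\le t\le T_\ell,\qquad u(t)=0\ \mbox{ for }t\ge T_*.
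\end{equation}

\begin{theorem}\label{t2}
Let $d=2,3$, $a=b=y_e$, $0<T_*\le1$ and $0<\beta<\frac12$, and let $m\ge3$ be an integer. Assume that $0<\sigma\le\frac1{400}$ and $(16m+10)\sigma\le\frac12-\beta$. There is $r_0>0$ such that, if $Y_0\in H$ and $|Y_0|\le r_0$, every solution of \eqref{P}, \eqref{fb2} belongs to $L^2(0,T_*;H^1)$, tends to zero in $L^2$ as $t\uparrow T_*$, and satisfies
$$Y(t)=0\quad\mbox{for all }t\ge T_*.$$
Moreover, $u\in C^m([0,\infty)\times\G)$ and
$$\sup_{t\ge0}|Y(t)|\le|Y_0|^\beta,\qquad \|u\|_{C^m([0,\infty)\times\G)}\le|Y_0|^\beta.$$
\end{theorem}

This second feedback is not finite-dimensional. It uses the whole state, and its frequency grows as the state approaches zero.

\section{Proofs}

In Sections 3.1--3.3, an integer $M\ge8$ is fixed and $0<T\le1$. Constants may depend on $M$, $\calo$, $\nu$, $a$, $b$, the chart, $\rho$ and $\eta$. They do not depend on $T$, $k$, $\vp$, $v$, $h$ or $Y_0$. We write $Q=(0,T)\times\calo$ and
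$$\|Y\|_\cale=\sup_{[0,T]}|Y(t)|+\|\na Y\|_{L^2(Q)}.$$

\subsection{The linear system}

For $\vf\in D(\cala)$, $y\in H^2$ and $p,\pi\in H^1$, integration by parts gives
\begin{equation}\label{green}
\<\call y+\na p,\vf\>-\<y,\call^*\vf+\na\pi\>=\int_\calo\pi\,\na\cdot y-\int_\G y\cdot(\pi n-\nu\pp_n\vf).
\end{equation}
Let $\psi\in H$ and $\vf(t)=e^{-(T-t)\cala^*}\psi$. The energy estimate, analyticity and Stokes regularity give, for integers $j,l\ge0$,
\begin{equation}\label{smooth}
\begin{gathered}
\|\vf\|_\cale\le C|\psi|,\qquad \|\pp_t^j\vf(t)\|_{H^{2l}}\le C_{j,l}(T-t)^{-j-l}|\psi|,\\
\|\pp_t^j\pi(\vf(t))\|_{H^{l+1}}\le C_l\|\pp_t^j\vf(t)\|_{H^{l+2}}.
\end{gathered}
\end{equation}
By \eqref{green}, each strong solution of \eqref{O} satisfies
\begin{equation}\label{dual}
\frac d{dt}\<w,\vf\>=\int_\G u\cdot S\vf .
\end{equation}
For any square integrable boundary field $u$ supported in $\{t\le T/2\}$, we define $L_Tu\in H$ by
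$$\<L_Tu,\psi\>=\int_0^T\!\!\int_\G u\cdot S\vf,\qquad\psi\in H.$$
By \eqref{flux}, $L_T[g]=L_T(gn)$.

Let $u\in C_0^\infty((0,T/2)\times\G)$ have zero flux. We call the solution $w$ of \eqref{O} with $w(0)=0$ the \emph{response} to $u$. It is smooth on $\overline Q$, and
\begin{equation}\label{resp}
w(T)=L_Tu,\qquad \sup_{[0,T]}\|w(t)\|_{C^1(\overline\calo)}\le C\|u\|_{C^3([0,T]\times\G)}.
\end{equation}
The identity follows from \eqref{dual}. For the estimate, let $\hat u(t)$ be the stationary Stokes extension of $u(t)$. Then $y=w-\hat u$ solves $y_t+\cala y=F:=-\Pi(\hat u_t+\call\hat u)$ and vanishes near $t=0$. Hence
$$\sup_t\|y_t\|_{H^1}\le C\|F_t\|_{L^2(Q)},\qquad \|y\|_{H^3}\le C(\|y_t\|_{H^1}+\|F\|_{H^1}+|y|).$$
These quantities and $\|\hat u\|_{H^3}$ are bounded by $C\|u\|_{C^3}$, and $H^3\subset C^1(\overline\calo)$.

Finally, for $F\in (L^2(Q))^d$, the backward problem
\begin{equation}\label{back}
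-\phi_t+\call^*\phi+\na\pi=F,\quad \phi(t)\in V,\quad\phi(T)=0,\quad\int_\G\rho\pi=0
\end{equation}
has a solution with
\begin{equation}\label{maxreg}
\|\phi_t\|_{L^2(Q)}+\|\phi\|_{L^2(H^2)}+\|\phi\|_{L^\infty(H^1)}+\|\pi\|_{L^2(H^1)}\le C\|F\|_{L^2(Q)}.
\end{equation}

\subsection{The oscillating boundary layer}

Given $v$, set
$$K=T^{-M}\big(1+\|v\|_{C^M([0,T/2]\times\G)}\big)\ge1.$$
From \eqref{G} we have
\begin{equation}\label{Gm}
\|G_k(v)\|_{C^m([0,T]\times\G)}\le CKk^{2m+1},\qquad m\le M.
\end{equation}
The next lemma shows that the linear effect of the wave at time $T$ is very small, whereas its quadratic effect is close to the linear effect of the tangential control $\chi^2v_\tau$.

\begin{lemma}\label{l1}
Let $w_1$ be the response to $[G_k(v)]$. Then
\begin{equation}\label{w1}
\sup_{[0,T]}\|w_1(t)\|_{C^1}\le CKk^7,\qquad \sup_{[3T/4,T]}|w_1(t)|\le CK^2k^{-M}.
\end{equation}
Moreover, for $\psi\in H$ and $\vf(t)=e^{-(T-t)\cala^*}\psi$,
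\begin{equation}\label{stress}
\Big|\int_0^TB(w_1,\vf,w_1)\,dt-\<L_T(\chi^2v_\tau),\psi\>\Big|\le CK^3k^{-1/2}|\psi|.
\end{equation}
\end{lemma}

\begin{proof}
We write $G_k(v)$ as a sum of $2(d-1)$ travelling waves:
\begin{equation}\label{waves}
G_k(v)=\sqrt k\sum_{\iota,\pm}\alpha_{\iota,\pm}\cos(\pm k\theta_\iota-\nu k^2t),\qquad
\alpha_{\iota,\pm}=\tfrac12\chi\,(1\pm c_\iota v\cdot e_\iota).
\end{equation}
The amplitudes have compact support in $(0,T/2)\times\G_1$ and $C^M$ norm at most $CK$.

\medskip\noindent\emph{Step 1. Proof of \eqref{w1}.}
The first bound follows from \eqref{resp} and \eqref{Gm}. Let $t'\in[3T/4,T]$. Then $w_1(t')\in H$ and, by \eqref{dual} and \eqref{flux},
$$\<w_1(t'),\psi\>=\int_0^{T/2}\!\!\int_\G G_k(v)\,\pi(e^{-(t'-t)\cala^*}\psi).$$
Insert \eqref{waves} and integrate by parts $M-1$ times in $t$. Since $t'-t\ge T/4$, \eqref{smooth} bounds the result by
$$Ck^{1/2-2(M-1)}KT^{-M}|\psi|\le CK^2k^{-M}|\psi|.$$

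\noindent\emph{Step 2. The profile.}
Consider one wave, with amplitude $\alpha$ and phase $\theta=\pm\theta_\iota$. Put $\xi=\na_\G\theta$, $\kappa=\kappa_\iota$, $\omega=\omega_\iota$ and
$$\mu=\sqrt{\kappa^2-\ii}=\omega-\frac{\ii}{2\omega}.$$
For $Z\ge0$, with primes denoting derivatives in $Z$, define
$$f(Z)=\frac{\mu e^{-\kappa Z}-\kappa e^{-\mu Z}}{\mu-\kappa},\qquad
\mathsf V=fn-\frac{\ii f'}{\kappa^2}\,\xi,\qquad
\mathsf P=\frac{\ii\mu\,e^{-\kappa Z}}{\kappa(\mu-\kappa)}.$$
These functions depend smoothly on the point of $\overline\G_1$. Together with their derivatives, they decay exponentially in $Z$, uniformly on $\overline\G_1$. Since $f(0)=1$ and $f'(0)=0$, we have $\mathsf V(0)=n$. Checking each of the two exponentials separately, we find
\begin{equation}\label{prof}
(\kappa^2-\ii)\mathsf V-\mathsf V''+\ii\mathsf P\xi-\mathsf P'n=0,\qquad \ii\xi\cdot\mathsf V-n\cdot\mathsf V'=0 .
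\end{equation}

We shall need $I_\iota=\Ims\int_0^\infty\bar ff'\,dZ$. Direct integration gives
$$|\mu-\kappa|^2\int_0^\infty\bar ff'\,dZ=\kappa\Big(\frac{|\mu|^2}{\mu+\kappa}-\frac{|\mu|^2}{2\kappa}-\frac{\kappa\mu}{2\omega}+\frac{\kappa\mu}{\bar\mu+\kappa}\Big).$$
We have $|\mu|^2=2\omega^2-\kappa^2$ and $|\mu\pm\kappa|^2=2\omega(\omega\pm\kappa)$. The imaginary part of the right side is therefore
$$-\frac\kappa{2\omega}\Big(\frac{\kappa(2\omega+\kappa)-|\mu|^2}{|\mu+\kappa|^2}-\frac\kappa{2\omega}\Big)=\frac{\kappa(2\omega+\kappa)(\omega-\kappa)}{4\omega^2(\omega+\kappa)}.$$
Recalling \eqref{c}, we obtain
\begin{equation}\label{I}
I_\iota=\frac{\kappa(2\omega+\kappa)}{8\omega^3(\omega+\kappa)},\qquad \frac{c_\iota I_\iota}{2\kappa_\iota^2}=-\nu .
\end{equation}

\noindent\emph{Step 3. Approximation of $w_1$.}
In a collar of $\G$, write $x=x'-s\,n(x')$ with $x'\in\G$ and $0\le s<s_0$. Let $\zeta\in C_0^\infty([0,s_0))$ equal $1$ near $0$. Summing over the waves, define
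$$(W,P)=\sqrt k\,\zeta(s)\,\Res\sum\alpha(t,x')\,e^{\ii(k\theta(x')-\nu k^2t)}\,(\mathsf V,\nu k\mathsf P)(x',ks).$$
Then $W=G_k(v)n$ on $\G$, $W$ vanishes for $t\notin(0,T/2)$, and $\|W\|_{L^2(Q)}\le CK$.

Let $\mathcal R=W_t+\call W+\na P$. We have $\na s=-n(x')$ and $\na(\theta\circ x')=\xi(x')+O(s)$. By \eqref{prof}, the terms of order $k^{5/2}$ in $\mathcal R$ and of order $k^{3/2}$ in $\na\cdot W$ cancel up to a factor $O(s)$. Since $s=Z/k$ and the profiles decay exponentially, this factor gains one power of $k$. All other terms contain at least one power of $k$ fewer. Thus, for some $c>0$, we have the pointwise bounds
\begin{equation}\label{res}
|\mathcal R(t,x)|\le CKk^{3/2}e^{-cks},\qquad |\na\cdot W(t,x)|\le CKk^{1/2}e^{-cks}.
\end{equation}

Let $(\phi,\pi)$ solve \eqref{back}, and apply \eqref{green} to $y=w_1-W$. At each time the trace of $y$ is a multiple of $\rho n$, so the boundary term vanishes. Integrating in time, we get
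$$\int_Q(w_1-W)\cdot F=\int_Q\big(\pi\,\na\cdot W-\mathcal R\cdot\phi\big).$$
The trace theorem on parallel surfaces and the condition $\phi|_\G=0$ give
$$\|\pi(\cdot,s)\|_{L^2(\G)}\le C\|\pi\|_{H^1},\qquad\|\phi(\cdot,s)\|_{L^2(\G)}\le Cs\|\phi\|_{H^2}.$$
Together with \eqref{maxreg} and \eqref{res}, this yields
\begin{equation}\label{app}
\|w_1-W\|_{L^2(Q)}\le CK\int_0^\infty(k^{1/2}+k^{3/2}s)e^{-cks}ds\le CKk^{-1/2}.
\end{equation}

\noindent\emph{Step 4. The Reynolds stress.}
Call a term negligible if it is bounded by the right side of \eqref{stress}. By \eqref{w1} and \eqref{smooth}, the integral of $B(w_1,\vf,w_1)$ over $(3T/4,T)$ is bounded by $CK^3k^{7-M}|\psi|$, so it is negligible. For $t\le3T/4$,
\begin{equation}\label{phi}
\|\vf(t)\|_{C^2(\overline\calo)}+\|\vf_t(t)\|_{H^2}\le CT^{-2}|\psi|\le CK|\psi|.
\end{equation}
By \eqref{app}, replacing $w_1$ by $W$ on this interval makes a negligible error.

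Next replace $\na\vf$, $\zeta$ and the Jacobian of $(x',s)\mapsto x$ by their values at $s=0$, and extend the integration to all $s>0$. The error is at most $CK^3|\psi|\int_0^\infty kse^{-cks}ds$, which is negligible. On $\G$ we have $(y\cdot\na)\vf=(y\cdot n)\pp_n\vf$ for every vector $y$. After the substitution $Z=ks$, we are left with
$$\int_0^{T/2}\!\!\int_\G\int_0^\infty(\mathsf W\cdot n)(\mathsf W\cdot\pp_n\vf)\,dZ\,dx'\,dt,\qquad
\mathsf W=\Res\sum\alpha\,e^{\ii(k\theta-\nu k^2t)}\,\mathsf V.$$

Expand the product using $\Res z_1\,\Res z_2=\frac12\Res(z_1z_2+\bar z_1z_2)$. The terms $z_1z_2$ contain the factor $e^{-2\ii\nu k^2t}$. They are negligible by one integration by parts in $t$ and \eqref{phi}. The terms $\bar z_1z_2$ coming from two different waves contain $e^{\ii k(\tilde\theta-\theta)}$, where $\theta\ne\tilde\theta$ belong to $\{\pm\theta_1,\dots,\pm\theta_{d-1}\}$. This phase is a nonzero linear function of the coordinates, so one integration by parts on $\G$ shows that these terms are negligible too.

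For each remaining diagonal term,
$$\frac{\alpha^2}2\,\Res\int_0^\infty(\overline{\mathsf V}\cdot n)(\mathsf V\cdot\pp_n\vf)\,dZ=\frac{\alpha^2I_\iota}{2\kappa_\iota^2}\ \xi\cdot\pp_n\vf,\qquad\xi=\pm\xi_\iota .$$
Since $\alpha_{\iota,+}^2-\alpha_{\iota,-}^2=\chi^2c_\iota\,v\cdot e_\iota$, it follows from \eqref{I} that the sum of the diagonal terms is
$$-\nu\chi^2\sum_\iota(v\cdot e_\iota)\,\xi_\iota\cdot\pp_n\vf=\chi^2v_\tau\cdot S\vf .$$
Integration over $(0,T)\times\G$ gives \eqref{stress}.
\end{proof}

\subsection{The nonlinear system on one sampling interval}

\begin{lemma}\label{l2}
Let $Y_0\in H$, $h\in C_0^\infty((0,T/2)\times\G)$, $\vp\ge0$ and $k\ge1$. Set
$$R_0=|Y_0|+\|h\|_{C^3},\qquad R=Kk^7\sqrt\vp,$$
and assume that $R_0+R\le1$. Then every solution of \eqref{P} on $[0,T]$ with $u=[h+\sqrt\vp\,G_k(v)]$ satisfies $\|Y\|_\cale\le C(R_0+R)$ and
\begin{equation}\label{step}
Y(T)=e^{-T\cala}Y_0+L_T(hn+\vp\chi^2v_\tau)+\sqrt\vp\,L_T(G_k(v)n)+r,
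\end{equation}
where
\begin{align}
|L_T(G_k(v)n)|&\le CK^2k^{-M},\label{lin}\\
|r|&\le CK^3k^{-1/2}\vp+CT^{-1/2}(R_0^2+R_0R+R^3).\label{rem}
\end{align}
\end{lemma}

\begin{proof}
Estimate \eqref{lin} is contained in \eqref{w1}. The response to $u$ is $w=w_0+\sqrt\vp\,w_1$, where $w_0$ is the response to $[h]$. Put
$$\Lambda=\sup_{[0,T]}\|w(t)\|_{C^1}\le C(R_0+R),\qquad D=|Y_0|+\Lambda^2 .$$
Let $z=Y-w$. In \eqref{E} we have $\<w_t+\call w,z\>=0$ and $|B(Y,z,w)|\le C\Lambda(\Lambda+|z|)|\na z|$. Gronwall's lemma gives $\|z\|_\cale\le CD$, and the bound for $\|Y\|_\cale$ follows.

Let $z_1$ solve
$$\pp_tz_1+\cala z_1=-\Pi\big((w\cdot\na)w\big),\qquad z_1(0)=Y_0.$$
It is smooth on $(0,T]\times\overline\calo$. Linear parabolic estimates and the embedding $H^2\subset L^\infty$ give
\begin{equation}\label{z1}
\|z_1\|_\cale\le CD,\qquad\|z_1\|_{L^2(T/2,T;L^\infty)}\le CT^{-1/2}D.
\end{equation}

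We estimate $z_2=z-z_1$ first in $L^2(Q)$ and then at time $T$. Test its equation with the solution $\phi$ of \eqref{back} for $F=z_2$. This test function is admissible by \eqref{maxreg} and density. Since $z_2(0)=0$,
\begin{align*}
\|z_2\|^2_{L^2(Q)}&=\int_0^T\big(B(z,\phi,z)+B(z,\phi,w)+B(w,\phi,z)\big)dt\\
&\le C\big(\|z\|^2_{L^2(L^4)}+\Lambda\|z\|_\cale\big)\|\phi\|_{L^\infty(H^1)}.
\end{align*}
Hence $\|z_2\|_{L^2(Q)}\le CD(D+\Lambda)$. We can therefore choose $s\in(T/2,T)$ from which \eqref{E} holds and such that
$$|z_2(s)|\le CT^{-1/2}D(D+\Lambda).$$
Apply \eqref{E} on $[s,T]$ with $w+z_1$ in place of $w$. The integrand on its right side becomes
$$B(Y,z_2,w+z_1)-B(w,z_2,w)=B(z,z_2,w)+B(w,z_2,z_1)+B(z,z_2,z_1).$$
This is at most $CD(\Lambda+\|z_1\|_{L^\infty})|\na z_2|$. By \eqref{z1} and Gronwall's lemma,
\begin{equation}\label{z2}
|z_2(T)|\le CT^{-1/2}D(D+\Lambda)\le CT^{-1/2}(R_0^2+R_0R+R^3).
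\end{equation}

Finally, for $\vf(t)=e^{-(T-t)\cala^*}\psi$,
$$\<z_1(T)-e^{-T\cala}Y_0,\psi\>=\int_0^TB(w,\vf,w)\,dt.$$
The right side differs from $\vp\int_0^TB(w_1,\vf,w_1)\,dt$ by at most $C(R_0^2+R_0R)|\psi|$. Since $Y(T)=L_Tu+z_1(T)+z_2(T)$, the conclusion follows from \eqref{stress} and \eqref{z2}.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

Take $M=10$. Constants may now also depend on $T$ and $\gamma$, but not on $k$ unless this is indicated.

\medskip\noindent\emph{Step 1. The matrices are invertible.}
A null vector of $\calf^1$ gives $\psi\in X\cap E^\perp$ with $\chi\,\pi(e^{t\cala^*}\psi)\equiv0$. By analyticity in $t$, $\psi\in E$. Hence $\psi=0$.

In the same way, the kernel of $\calf^0$ corresponds to the space of those $\psi\in E$ for which $\rho\,\pp_ne^{t\cala^*}\psi=0$ for all $t$. This space is $\cala^*$-invariant. If it is not zero, its complexification contains an eigenfunction $\vf\ne0$ such that $\pi(\vf)$ and $\pp_n\vf$ vanish on $\{\rho>0\}$. This is excluded by a classical unique continuation property (compare \cite{FL}), whose proof for smooth coefficients we recall.

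Add to $\calo$ a small ball centered at a point of $\{\rho>0\}$. Extend $a,b$ smoothly, and extend $\vf$ and $\pi=\pi(\vf)$ by zero. The extended pair is locally in $H^2\times H^1$ and solves $\call^*\vf+\na\pi=\lambda\vf$, $\na\cdot\vf=0$. It is smooth by interior regularity. Taking the curl, and using $\Delta\vf=-\mathrm{curl\,curl}\,\vf$, we see that $\Psi=(\vf,\mathrm{curl}\,\vf)$ satisfies the pointwise inequality
$$|\Delta\Psi|\le C(|\Psi|+|\na\Psi|).$$
By Aronszajn's theorem \cite{A}, a solution of this inequality on a connected open set vanishes identically if it vanishes on a nonempty open subset. Thus $\vf=0$, a contradiction.

\medskip\noindent\emph{Step 2. The linear part.}
Let $\vp,h,v$ be given by \eqref{hv}. The field $v$ is tangential, $K\le C$, and $\|h\|_{C^3}\le C|y|$. Define a bounded linear operator on $H$ by
$$\Phi y=e^{-T\cala}y+L_T(hn).$$
Since $e^{-(T-t)\cala^*}\vf_j(T)=\vf_j(t)$, and $\rho\pi_j=0$ for $j\le N_0$, the definitions give
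\begin{equation}\label{alg}
\begin{gathered}
\<\Phi y,\vf_j(T)\>=0\quad(j>N_0),\qquad \<\Phi y,\vf_j(T)\>=y_j\quad(j\le N_0),\\
\<L_T(\vp\chi^2v),\vf_j(T)\>=-y_j,\quad\<L_T(G_k(v)n),\vf_j(T)\>=0\quad(j\le N_0).
\end{gathered}
\end{equation}
The vectors $\vf_j(T)$ form a basis of $X$, and the first $N_0$ of them form a basis of $E$. Hence $\Phi_0=\Phi(I-P_E)$ maps $H$ into $X^\perp$. On $X^\perp$ it coincides with $e^{-T\cala}$.

The space $X^\perp$ is the spectral subspace of $\cala$ for $\Res\lambda>\gamma$. We can therefore choose $\vartheta<e^{-\gamma T}$ larger than the spectral radius of $\Phi_0$. The norm $\|y\|=\sup_{\ell\ge0}\vartheta^{-\ell}|\Phi_0^\ell y|$ is equivalent to $|y|$, and
\begin{equation}\label{contr}
\|\Phi y\|\le\vartheta\|y\|+C|P_Ey|.
\end{equation}

\noindent\emph{Step 3. Contraction.}
Set
$$\caln(y)=|P_Ey|^{1/2}+k^9\|y\|.$$
Suppose that $\caln:=\caln(Y_0)\le k^{-22}$. In Lemma \ref{l2} we have $R_0\le Ck^{-9}\caln$ and $R\le Ck^7\caln$. The lemma therefore applies for large $k$, and
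$$|r|\le C\big(k^{-1/2}+k^{-18}+k^{-2}+k^{21}\caln\big)\caln^2\le Ck^{-1/2}\caln^2 .$$
By \eqref{step} and \eqref{alg}, $P_EY(T)=P_Er$. Thus
$$|P_EY(T)|^{1/2}\le Ck^{-1/4}\caln.$$
On the other hand, \eqref{step}, \eqref{lin} and \eqref{contr} give
$$\|Y(T)\|\le\vartheta\|Y_0\|+C\caln^2+Ck^{-10}\caln.$$
Consequently, for all sufficiently large $k$,
$$\caln(Y(T))\le(\vartheta+Ck^{-1/4})\,\caln(Y_0)\le e^{-\gamma T}\caln(Y_0).$$
Fix such a $k$, and choose $r_0$ so that $|Y_0|\le r_0$ implies $\caln(Y_0)\le k^{-22}$. By induction, $\caln(Y(\ell T))\le e^{-\gamma\ell T}\caln(Y_0)$. For $t\in[\ell T,(\ell+1)T]$, Lemma \ref{l2} and \eqref{hv} give
$$|Y(t)|+\|u(t)\|_{C^m(\G)}\le C_{k,m}\,\caln(Y(\ell T)).$$
This proves \eqref{decay}.\qed

\medskip
For the linear feedback of Remark \ref{r1}, the period map of \eqref{O} is $y\mapsto\Phi y+L_T(\vp\chi^2v)$. By \eqref{alg}, it sends $H$ into $E^\perp$, where it equals $\Phi_0$. This proves the assertion made in that remark.

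\subsection{Proof of Theorem \ref{t2}}

We use the following known result. It is the dual form of the observability estimate given by the Carleman inequality of Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite[Theorem 1]{FGIP}; see also \cite[Section 1.4]{XXZ}.

\begin{quote}
\emph{Let $\widetilde\calo\subset\rr^d$ be a smooth bounded domain, $\calo_0\subset\widetilde\calo$ a nonempty open set, and $a=b$ a Lipschitz solenoidal field on $\widetilde\calo$. There is $C$ such that, for $0<\tau\le1$ and $y_0\in H(\widetilde\calo)$, one can find $F$ with $\|F\|_{L^2((0,\tau)\times\calo_0)}\le e^{C/\tau^4}\|y_0\|_{L^2}$ for which the solution of
$$y_t+\call y+\na p=\mathbf 1_{\calo_0}F,\quad\na\cdot y=0,\quad y|_{\pp\widetilde\calo}=0,\quad y(0)=y_0$$
satisfies $y(\tau)=0$.}
\end{quote}

The value $4$ of the exponent affects only the choice of the times $t_\ell$. Fix an integer $M\ge1/\sigma$; then $M\ge\max(m,8)$. Below, $\calk$ denotes quantities of the form $e^{C/T^4}$, where $C$ is independent of $T\in(0,1]$ and of the data and may change from line to line.

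\medskip\noindent\emph{Step 1. Boundary observability.}
We claim that, for $\psi\in H$ and $\vf(t)=e^{-(T-t)\cala^*}\psi$,
\begin{equation}\label{obs}
|\vf(0)|\le\calk\,\|\chi S\vf\|_{L^2((0,T)\times\G)}.
\end{equation}
Take a small open piece $\G_2$ of $\G$ which is a graph and on which $\rho$ has a positive lower bound. Push it outward by a smooth bump. This gives a smooth domain $\widetilde\calo\supset\calo$ with $\G\setminus\G_2\subset\pp\widetilde\calo$, and we choose a ball $\calo_0\subset\widetilde\calo\setminus\overline\calo$. The field $y_e$ has a smooth solenoidal extension to $\widetilde\calo$. To obtain it, flatten the graph by a volume-preserving shear, extend the first $d-1$ components of the transported field, and recover the last one by integrating the divergence condition.

Extend $y_0\in V$ by zero, and use the quoted result to drive it to zero during $[T/8,3T/8]$. The restriction of the controlled solution $y$ to $\calo$ is a strong solution of \eqref{O}. Its trace vanishes outside $\G_2$ and, by the energy estimate, has $L^2$ norm at most $\calk|y_0|$. By \eqref{dual},
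$$|\<y_0,\vf(T/8)\>|=\Big|\int_{T/8}^{3T/8}\!\!\int_{\G_2}y\cdot S\vf\Big|\le\calk\,|y_0|\,\|\chi S\vf\|_{L^2}.$$
Since $V$ is dense in $H$ and $|\vf(0)|\le C|\vf(T/8)|$, this proves \eqref{obs}.

\medskip\noindent\emph{Step 2. A superlinear estimate.}
Let $0<\vp=|Y_0|\le1$. Define $\psi$, $v=S\vf$ and $k$ by \eqref{U2} with $y=Y_0$, and put $h=\vp\chi^2v\cdot n$. By the definition of $\psi$ and \eqref{obs},
$$\|\chi S\vf\|^2_{L^2}+\vp^{2\sigma}|\psi|^2=-\vp^{-1}\<Y_0,\vf(0)\>\le\calk\,\|\chi S\vf\|_{L^2}.$$
Hence $|\psi|\le\calk\vp^{-\sigma}$. By \eqref{smooth}, the quantities in Lemma \ref{l2} satisfy
$$K\le\calk\vp^{-\sigma},\qquad R_0\le\calk\vp^{1-\sigma},\qquad R\le\calk\vp^{1/2-57\sigma}.$$
Since $hn+\vp\chi^2v_\tau=\vp\chi^2v$, the first two terms on the right of \eqref{step} add up to
$$e^{-T\cala}Y_0+\vp\,\calg_T\psi=-\vp^{1+2\sigma}\psi,$$
whose norm is at most $\calk\vp^{1+\sigma}$. For the other terms we have
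\begin{gather*}
K^2k^{-M}\sqrt\vp\le\calk\vp^{8},\qquad K^3k^{-1/2}\vp\le\calk\vp^{1+\sigma},\\
T^{-1/2}(R_0^2+R_0R+R^3)\le\calk\vp^{3/2-171\sigma}\le\calk\vp^{1+\sigma}.
\end{gather*}
Provided that $R_0+R\le1$, Lemma \ref{l2} and \eqref{Gm} thus give, for $u=\widetilde U_T(Y_0)$,
$$|Y(T)|\le\calk\vp^{1+\sigma},\qquad\|Y\|_\cale+\|u\|_{C^m}\le\calk\vp^{1/2-(16m+9)\sigma}\le\calk\vp^{\beta+\sigma}.$$
Choose $C_0>0$ such that $e^{C_0/T^4}$ is at least twice each of the finitely many factors $\calk$ above, for all $T\le1$. Put
$$\bar\vp(T)=\exp\Big(-\frac{2C_0}{\sigma T^4}\Big).$$
If $\vp\le\bar\vp(T)$, then $2\calk\le\vp^{-\sigma/2}$. It follows that $R_0+R\le1$ and
\begin{equation}\label{super}
|Y(T)|\le\vp^{1+\sigma/2},\qquad\|Y\|_\cale+\|u\|_{C^m([0,T]\times\G)}\le\vp^\beta .
\end{equation}
If $Y_0=0$, then $u=0$ and $Y=0$ by \eqref{E}, so \eqref{super} still holds.

\medskip\noindent\emph{Step 3. Iteration.}
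The sampling times were chosen so that $T_{\ell+1}^{-4}=(1+\sigma/2)T_\ell^{-4}$, that is,
$$\bar\vp(T_{\ell+1})=\bar\vp(T_\ell)^{1+\sigma/2}.$$
Let $r_0=\bar\vp(T_0)<1$. If $|Y_0|\le r_0$, induction and \eqref{super} give
$$|Y(t_\ell)|\le|Y_0|^{(1+\sigma/2)^\ell}\le\bar\vp(T_\ell),\qquad\ell\ge0.$$
On $[t_\ell,t_{\ell+1}]$, the energy norm of $Y$ and the $C^m$ norm of $u$ are therefore at most $|Y_0|^{\beta(1+\sigma/2)^\ell}$. These numbers are summable. Hence $Y\in L^2(0,T_*;H^1)$ and $|Y(t)|\to0$ as $t\uparrow T_*$. All derivatives of $u$ of order at most $m$ tend uniformly to zero, so $u$ is of class $C^m$ across $T_*$. After $T_*$ the control vanishes, and \eqref{E} shows that the only continuation from $Y(T_*)=0$ is zero.\qed

\section{Normal stabilization of a flow in a ball}

Let $\calo$ be the unit ball of $\rr^d$ and let $b=0$. If $d=3$, take $a=c(-x_1,-x_2,2x_3)$ with $c\ge0$. If $d=2$, take $a=0$ and $c=0$. The case $c=0$ is system \eqref{NS} near the state of rest. Let $j_*$ be the first positive zero of the Bessel function $J_{d/2}$, and set
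$$\vf_0(x)=|x|^{-d/2}J_{d/2}(j_*|x|)\,(-x_2,x_1,0),\qquad\lambda=\nu j_*^2-c,$$
omitting the last component when $d=2$. Such rotational modes are the standard examples of Stokes eigenfunctions with constant pressure. They play the role of the streamwise-invariant modes in the channel of \cite{CE}. In the next statement, the controls are arbitrary normal fields and may act on all of $\G$.

\begin{theorem}\label{t3}
{\rm(i)} Every solution of the linear system \eqref{O} with normal boundary values satisfies
$$\<w(t),\vf_0\>=e^{-\lambda t}\<w(0),\vf_0\>.$$
Thus normal controls cannot stabilize \eqref{O} at a rate greater than $\lambda$. If $c\ge\nu j_*^2$, they cannot stabilize it at all.

{\rm(ii)} Let $\gamma>\max(\lambda,0)$, $\beta>0$ and $C>0$. Suppose that, for each sufficiently small $Y_0\in H$, system \eqref{P} has a solution with normal boundary values such that $|Y(t)|\le Ce^{-\gamma t}|Y_0|^\beta$ for all $t\ge0$. Then $\beta\le\frac12$.
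\end{theorem}

\begin{proof}
The field $\vf_0$ is smooth and solenoidal, vanishes on $\G$, and satisfies $-\Delta\vf_0=j_*^2\vf_0$. Hence $\call^*\vf_0=\lambda\vf_0$ and $\pi(\vf_0)=0$, so $S\vf_0$ is tangential. Testing \eqref{O} with $\vf_0$, the boundary term in \eqref{green} vanishes, which gives (i).

For \eqref{P}, the same computation gives
$$\frac d{dt}\<Y,\vf_0\>+\lambda\<Y,\vf_0\>=B(Y,\vf_0,Y).$$
Multiply by $e^{\lambda t}$ and integrate over $(0,\infty)$. Under the assumption of (ii), we get
$$|\<Y_0,\vf_0\>|\le C'\int_0^\infty e^{\lambda t}|Y(t)|^2dt\le C''|Y_0|^{2\beta}.$$
Taking $Y_0=\delta\vf_0$ and letting $\delta\downarrow0$, we conclude that $2\beta\le1$.
\end{proof}

Thus the linear stabilization theorem of \cite{B} has no general counterpart for normal controllers. For $d=3$ and $c>\nu j_*^2$, the linear system has a growing mode which no normal control can influence. Theorem \ref{t1} nevertheless stabilizes the nonlinear system at any rate, from any open piece of the sphere. Part (ii) shows that the square root in \eqref{decay} is optimal and, with $c=0$, that the bound on $Y$ in Theorem \ref{t2} cannot hold for any $\beta>\frac12$. We do not know whether the endpoint $\beta=\frac12$ can be attained in finite time.

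\end{document}
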